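\documentclass[10pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\def\prob{\mathbb{P}}
\def\expe{\mathbb{E}}
\def\F{\mathbb{F}}
\def\mc{\mathcal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sur}{sur}
\DeclareMathOperator{\Agr}{Agr}

\title{Robust secret sharing with optimal overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In robust secret sharing, a secret of $m$ bits is divided among $n=2t+1$ parties. Any $t$ of them learn nothing about it, and it can be recovered with error probability $2^{-\kappa}$ even if $t$ shares are forged. Shares must have at least $m+\kappa-O(1)$ bits, while the best known constructions for large $n$ use $m+O(\kappa\log n(\log n+\log m))$ bits. This paper gives a scheme whose shares have $m+O(\kappa+\log n+\log m)$ bits. The optimal overhead is therefore $\Theta(\kappa)$ whenever $\kappa\ge\log(nm)$. The scheme is perfectly private, runs in polynomial time, and reconstructs in two rounds against an adaptive rushing adversary. It adapts a strategy for channels whose jammer sees the codeword, in which a list decoder is followed by authentication with a short key.
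\end{abstract}

\section{Introduction}

Systems that store keys or sensitive records often spread them over many servers, so that an intruder who breaks into some of the servers learns nothing. An intruder who can read a server can usually write to it as well. The owner of the data must then recover it from a collection of shares, some of which are forged. We are interested in how much extra storage this protection requires when the intruder has unlimited computing power.

Suppose that $t$ of the $n$ servers are corrupted. If $t<n/3$, Shamir's scheme \cite{Shamir} with Reed--Solomon decoding needs no extra storage \cite{McElieceS}. If $t\ge n/2$, recovery is impossible. The extreme feasible case is $n=2t+1$. Here some error probability $2^{-\kappa}$ is unavoidable, and the shares must be longer than the secret by about $\kappa$ bits. This leads to two questions. Do $O(\kappa)$ extra bits suffice, even when $n$ is much larger than $\kappa$? Do they still suffice if the decoder must be efficient and the adversary can listen to the reconstruction?

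In this paper we answer both questions affirmatively for all $\kappa\ge\log(nm)$, where $m$ is the length of the secret. Our starting point is the arbitrarily varying channel with ``nosy noise'' studied by Sarwate and Gastpar \cite{SarwateG}, building on Langberg \cite{Langberg}. In that model the jammer sees the codeword but not a key held by the encoder and decoder. A list decoder reduces the received word to a few candidates, and the key identifies the right one. Because the list is fixed before the key comes into play, a key of logarithmic length is enough. An adversary who listens to the reconstruction of a secret is in the position of this jammer, provided that the parties send their data first and their keys second.

Two obstacles prevent a direct translation. First, our decoder has no key of its own. It must collect keys from the parties, and $t$ of them may lie. We give each party a key with which it checks $d=O(\kappa+\log n)$ randomly chosen parties, and we derandomize these checks until the key and the tags together cost $O(1)$ bits per check, apart from an additive $O(\log m)$. The parties then vote on the list. Second, if nearly $t$ shares are altered, the code operates at its capacity and no short list is available. For this case we give a decoder that locates the altered shares using a maximum matching and one local correction step.

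\subsection*{Related work and context}

The first scheme for $n=2t+1$ is due to Rabin and Ben-Or \cite{RabinB}. Every party authenticates every other, and the overhead grows like $n\kappa$. Cramer, Damg{\aa}rd and Fehr \cite{CramerDF} reduced the overhead to roughly $\kappa+n$ with an exponential-time decoder. Cevallos, Fehr, Ostrovsky and Rabani \cite{CevallosFOR} obtained $O(\kappa+n(\log n+\log m))$ in polynomial time, using short tags that may individually be forged. The lower bound of about $\kappa$ goes back to Carpentieri, De Santis and Vaccaro \cite{CarpentieriDV}.

Bishop, Pastro, Rajaraman and Wichs \cite{BishopPRW} removed the linear dependence on $n$. Their overhead is $\kappa\cdot\mathrm{polylog}(n,m)$, for an adversary who does not see the honest shares during reconstruction. Fehr and Yuan \cite{FehrY19,FehrY20} and Manurangsi, Srinivasan and Vasudevan \cite{ManurangsiSV} treated \textit{rushing} adversaries, who do see them. To our knowledge the best bound for large $n$ is the overhead $O(\kappa\log n(\log n+\log m))$ of \cite{ManurangsiSV}, with two rounds. We know of no earlier scheme with overhead $O(\kappa)$ for $n\gg\kappa$, even with an inefficient decoder and no rushing. The problem changes if $t\le(1/2-\epsilon)n$. There list decoding always applies, and it has been combined with authentication in \cite{CramerDDFS,Cheraghchi}. In coding theory this combination also appears in \cite{Guruswami03}.

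We reuse several ideas from these works. A hidden sparse graph of checks, with tags masked by pads, comes from \cite{BishopPRW}. So does the distinction between corrupted parties who alter their data and those who do not. Folded Reed--Solomon codes are used in \cite{FehrY19} for the case where the latter are numerous. The goal of finding a set of shares on which unique decoding succeeds is as in \cite{CevallosFOR,ManurangsiSV}. A related problem of finding liars in an expander is studied in \cite{AlonMP}. What is new here is the constant cost per check, together with a decoder that works with such weak checks when the corrupted parties choose their keys after seeing all the others.

Section \ref{sec:model} defines the problem and Section \ref{sec:main} states the results. Section \ref{sec:keys} develops the short keys. The dealer is described in Section \ref{sec:share} and the decoder in Section \ref{sec:rec}. The probability estimates and the converse are proved in the Appendix.

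\section{Models and definitions}\label{sec:model}

Throughout, $t\ge1$, $n=2t+1$ and $[n]=\{1,\dots,n\}$. Logarithms are to base $2$, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\subsection{Secret sharing}

A \textit{scheme} consists of a randomized dealer and a deterministic decoder. The dealer maps a secret $M\in\{0,1\}^m$ to shares $\sigma_1,\dots,\sigma_n$ and gives $\sigma_j$ to party $j$. The decoder maps $n$ purported shares to an estimate of $M$. If every share has at most $m+\omega$ bits, the scheme has \textit{overhead} $\omega$.

An adversary may \textit{corrupt} up to $t$ parties, one at a time, and it learns the share of each party it corrupts. The scheme is \textit{perfectly private} if, for every such adversary, the distribution of what it learns does not depend on $M$.

\subsection{Reconstruction}

Each share has two parts, which are sent to the decoder in two rounds. A \textit{rushing} adversary knows $M$ and may corrupt parties at any time, up to $t$ in total. In each round it first sees that round's message from every party. It may then corrupt more parties and replace the message of any corrupted party. The messages are then delivered and can no longer be changed. Missing or malformed messages are replaced by default values.

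A \textit{non-rushing} adversary also knows $M$, but sees only the shares of the corrupted parties. Against it the two rounds can be merged.

The \textit{error} of a scheme is the probability that the decoder does not output $M$, maximized over secrets and adversaries.

\section{Main results and contributions}\label{sec:main}

\subsection{Achievability}

Our main result is the following construction. It is proved in Section \ref{sec:proof}.

\begin{theorem}\label{thm:main}
For all positive integers $t,m,\kappa$ there is a perfectly private scheme for $n=2t+1$ parties with overhead
\begin{align*}
O(\kappa+\log n+\log m)
\end{align*}
and error at most $2^{-\kappa}$ against rushing adversaries. Reconstruction takes two rounds, and the dealer and decoder run in time polynomial in $n$, $m$ and $\kappa$.
\end{theorem}

The adversary in this theorem may even corrupt a party after seeing its second message, and then replace that message.

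\subsection{Converse}

The matching lower bound is known in essence \cite{CarpentieriDV}. We include a proof for our definitions in the Appendix.

\begin{theorem}\label{thm:conv}
Let $\kappa\ge4$. A perfectly private scheme for $n=2t+1$ parties with error at most $2^{-\kappa}$ against non-rushing adversaries has overhead at least $\kappa-7$.
\end{theorem}

Together the theorems show that the optimal overhead is $\Theta(\kappa)$ for all $\kappa\ge\max\{8,\log(nm)\}$. In this range, rushing and the demand for efficiency cost at most a constant factor. For smaller $\kappa$ we do not know whether the additive logarithms are necessary.

\begin{example}[Negligible error]
In cryptographic use $n$ and $m$ are polynomial in $\kappa$. Take $n$ and $m$ of order $\kappa^2$. The bound of \cite{CevallosFOR} is then of order $\kappa^2\log\kappa$, and that of \cite{ManurangsiSV} is of order $\kappa\log^2\kappa$. Theorem \ref{thm:main} gives $O(\kappa)$.
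\end{example}

\begin{example}[Inverse polynomial error]
Take $m=n$ and error $n^{-10}$. The bound of \cite{ManurangsiSV} is of order $\log^3n$. Theorems \ref{thm:main} and \ref{thm:conv} show that the optimal overhead is $\Theta(\log n)$.
\end{example}

\section{Two ways to shorten the keys}\label{sec:keys}

A check consists of a target, a hash function and a tag. Independent choices would cost $\log n$ bits for each target and about $\log m$ bits for each hash function. In this section we generate all $d$ checks of a party from one short key. We fix
\begin{align*}
\delta=10^{-4},\qquad b=18,\qquad d=\lceil C(\kappa+\log n)\rceil,
\end{align*}
where $C\ge1$ is an absolute constant chosen in Lemma \ref{lem:typical}.

\subsection{Derandomizing the targets: expander walks}

There is a constant $D$ such that for every $n$ one can construct, in polynomial time, a $D$-regular multigraph on $[n]$ whose transition matrix has all eigenvalues but the first in $[-1/4,1/4]$. For instance, add loops to the graphs of \cite[Lemma 2.1]{Dinur} and take a power. A \textit{walk} $v_1,\dots,v_d$ starts at a uniform vertex and follows uniform edges. As in \cite{AjtaiKS}, the benefit is that it is described by $\log n+O(d)$ bits.

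\begin{lemma}[Visits to a set]\label{lem:walk}
Let $U\subseteq[n]$ and $\mu=|U|/n$, and let $R$ be the number of $\ell\in[d]$ with $v_\ell\in U$. For $0<z\le1$ and $\epsilon>0$,
\begin{align}
\expe[z^R]&\le\exp\left(-\tfrac34(1-z)\mu d\right),\label{eq:low}\\
\expe[2^R]&\le\exp(3\mu d),\label{eq:up}\\
\prob(|R-\mu d|\ge\epsilon d)&\le2\exp(-3\epsilon^2d/16).\label{eq:chern}
\end{align}
\end{lemma}

\subsection{Derandomizing the tags: message authentication}

Each party $j$ will hold a \textit{record} $x_j=(u_j,r_j)$. It consists of a data block $u_j\in\{0,1\}^L$ and a pad $r_j$ in the field $\F=\mathrm{GF}(2^w)$, where
\begin{align*}
w=8bd+\kappa+3+\lceil\log(n(bd+1)(L+1))\rceil.
\end{align*}
With this choice,
\begin{align}
\theta:=2^{8bd-w}(bd+1)(L+1)\le 2^{-\kappa-3}/n.\label{eq:theta}
\end{align}
We identify the record with the polynomial $x_j(z)=r_j+\sum_{p=1}^Lu_{j,p}z^p$ over $\F$.

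The \textit{key} of party $i$ consists of a walk $v_{i1},\dots,v_{id}$ and two elements $\alpha_i,\beta_i\in\F$, all uniform and independent. The $\ell$-th \textit{check} of party $i$ has target $v_{i\ell}$. Its \textit{tag} consists of the $b$ bits
\begin{align}
\tau_{ie}=\Tr\left(\beta_i\,\alpha_i^{e(L+1)}\,x_{v_{i\ell}}(\alpha_i)\right),\quad(\ell-1)b<e\le\ell b,\label{eq:tag}
\end{align}
where $\Tr:\F\to\mathrm{GF}(2)$ is the trace. This is a variant of the small-bias construction in \cite{AlonGHP}. Given purported records $x_1',\dots,x_n'$, the check \textit{passes} if (\ref{eq:tag}) also holds with $x'$ in place of $x$, and otherwise it \textit{fails}. Checks are always counted with multiplicity.

We call the $n$ keys \textit{masking} if the following holds for every $j$. The elements $\beta_i\alpha_i^{e(L+1)}$, taken over all pairs $(i,e)$ for which the tag bit $\tau_{ie}$ has target $j$, are linearly independent over $\mathrm{GF}(2)$.

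\begin{lemma}[Short tags]\label{lem:tags}
\begin{enumerate}
\item[(a)] Fix the records, the purported records and the walk of party $i$. A check on a target $j$ with $x_j'=x_j$ always passes. The joint law of the outcomes of the other checks of $i$ is within total variation distance $\theta$ of the law in which they pass independently, each with probability $2^{-b}$.
\item[(b)] Independent keys are masking except with probability at most $n(e^{-2d}+\theta)$.
\end{enumerate}
\end{lemma}

\section{Sharing the secret}\label{sec:share}

\subsection{List-decodable codes}

The data blocks come from an interleaved folded Reed--Solomon code \cite{GuruswamiR}. Put $\nu=4/\delta$ and $k=\nu^2+\nu$. Let $q$ be the least power of two greater than $k(n+1)$, let $\gamma$ be a primitive element of $\mathrm{GF}(q)$, and let $\lambda=\lceil m/(k\log q)\rceil$.

A \textit{codeword} $g$ is a tuple of $\lambda$ polynomials over $\mathrm{GF}(q)$ of degree less than $k(t+1)$. For $1\le j\le n+1$, its \textit{block} $g[j]$ consists of the values of these polynomials at $\gamma^{k(j-1)},\dots,\gamma^{kj-1}$. A block has
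\begin{align*}
L=\lambda k\log q=m+O(\log n)
\end{align*}
bits. By interpolation, any $t+1$ blocks may be prescribed freely, and they determine the codeword.

Given blocks $u_1',\dots,u_n'$, write $\Agr(g)=\{j\in[n]:g[j]=u_j'\}$ and define the list
\begin{align*}
\mc{L}=\{g:|\Agr(g)|\ge t+1+\delta n\}.
\end{align*}

\begin{lemma}[Polynomial list size]\label{lem:list}
The list $\mc{L}$ has $n^{O(1)}$ members and can be computed in time polynomial in $n$ and $m$.
\end{lemma}

\subsection{The sharing strategy}

\textbf{Algorithm I: The dealer}
\begin{enumerate}
\item Choose a codeword $f$ uniformly among those for which $f[n+1]$ is the secret $M$, padded with zeros. Put $u_j=f[j]$ for $j\in[n]$.
\item Choose the pads and the keys uniformly and independently.
\item\label{step:zero} If the keys are masking, compute the tags by (\ref{eq:tag}). Otherwise set all tags to zero.
\item Give party $j$ its record $x_j$, to be sent in the first round. Also give it its key and its $d$ tags, to be sent in the second round.
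\end{enumerate}

A share has $L+3w+bd+\log n+O(d)$ bits, which is $m+O(\kappa+\log n+\log m)$.

\begin{lemma}[Privacy]\label{lem:priv}
Algorithm I is perfectly private.
\end{lemma}

\begin{IEEEproof}
Condition on the keys, which are independent of $f$, and suppose first that they are masking. The vector $\tau^{(j)}$ of all tag bits with target $j$ is the sum of a function of $u_j$ and a surjective $\mathrm{GF}(2)$-linear function of $r_j$. Hence the vectors $\tau^{(j)}$ are uniform, mutually independent and independent of $f$. Given these vectors and $f$, the pads are independent, and $r_j$ is uniform on a set determined by $\tau^{(j)}$ and $u_j$. If the keys are not masking, the tags are constant and the pads are uniform.

In both cases each share $\sigma_j$ can be generated as a function of $u_j$ and of one common random variable $\Xi$, which is independent of $f$ and whose law does not depend on $M$. Give $\Xi$ to the adversary. It then learns only $t$ adaptively chosen blocks $u_j$. Any $t$ of these blocks are uniform and independent whatever $M$ is. Thus the probability of each sequence of answers does not depend on $M$.
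\end{IEEEproof}

\section{Reconstruction against a rushing adversary}\label{sec:rec}

\subsection{The decoding strategy}

Let $x_j'=(u_j',r_j')$ be the records delivered in the first round. The decoder evaluates the checks of every party on these records, using the key and tags delivered for that party in the second round.

The \textit{conflict graph} is the undirected graph on $[n]$, with loops allowed, that joins $i$ and $j$ when one of them has a failed check on the other. For $U\subseteq[n]$, let $N(U)$ be the set of vertices with a neighbor in $U$. The \textit{surplus} of $U$ is
\begin{align*}
\sur(U)=|U|-|N(U)|.
\end{align*}
A set of maximum surplus can be found from a maximum matching in the bipartite double cover of the graph, by the deficiency form of Hall's theorem \cite{LovaszP}. Such sets are familiar from the linear relaxation of vertex cover \cite{NemhauserT}.

\textbf{Algorithm II: The decoder}
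\begin{enumerate}
\item\label{step:list} Compute $\mc{L}$. Say that party $i$ \textit{endorses} $g\in\mc{L}$ if it has at least $(t/n+\delta/2)d$ passing checks on $\Agr(g)$. If some $g$ is endorsed by at least $t+1$ parties, output the secret in $g[n+1]$ and stop.
\item\label{step:match} Find a set $U$ of maximum surplus. Put $I=U\setminus N(U)$ and $X=N(I)$.
\item\label{step:rescue} Let $T$ be the set of parties outside $X$ that have at most $d/100$ passing checks on $X$. Let $Y$ be the set of parties in $X$ that receive at least $d/8$ passing checks from $T$.
\item\label{step:rs} Put $S=([n]\setminus X)\cup Y$. Recover each of the $\lambda$ polynomials from the blocks $u_j'$, $j\in S$, by Reed--Solomon unique decoding, and output the resulting secret.
\end{enumerate}

Step \ref{step:list} is list decoding followed by authentication. Step \ref{step:match} produces a set $X$ of suspects that contains almost all altered records. The adversary can also place some unaltered records in $X$ by making false accusations. Step \ref{step:rescue} restores most of those.

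\subsection{Typical keys}

Until Section \ref{sec:proof} we analyze a \textit{modified dealer}, who always computes the tags by (\ref{eq:tag}). Define
\begin{align*}
A=\{j:x_j'\ne x_j\},\qquad G=[n]\setminus A,\qquad s=t-|A|.
\end{align*}
Then $s\ge0$ and $|G|=t+1+s$. We call $s$ the \textit{slack}. Let $H_0$ be the set of parties not yet corrupted when the first round is delivered. Let $H$ be any set of $t+1$ parties that are never corrupted. Then
\begin{align}
H\subseteq H_0\subseteq G,\qquad|G\setminus H|=s.\label{eq:sets}
\end{align}

The next lemma concerns the checks defined by the \textit{true} keys and tags of the parties in $H_0$. For parties in $H$, these are also the checks that the decoder sees. For $Z\subseteq H_0$ and $J\subseteq[n]$, let $e(Z,J)$ be the number of these checks made by $Z$ on $J$.

\begin{lemma}[Typical keys]\label{lem:typical}
If $C$ is a sufficiently large absolute constant, then the following all hold, except with probability at most $2^{-\kappa-1}+n\theta$.
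\begin{enumerate}
\item[(T1)] Every $i\in H_0$ has fewer than $\delta d/4$ passing checks on $A$. Every $j\in A$ receives fewer than $d/16$ passing checks from $H_0$.
\item[(T2)] For every $i\in H_0$ and $g\in\mc{L}$, the number of checks of $i$ on $\Agr(g)\cap G$ differs from $d|\Agr(g)\cap G|/n$ by less than $\delta d/4$.
\item[(T3)] Every party receives at least $d/4$ checks from $H_0$.
\item[(T4)] For every integer $1\le h\le5\delta n$ and all $Z\subseteq H_0$ and $J\subseteq[n]$ of size at most $h$, we have $e(Z,J)<dh/200$.
\item[(T5)] If $s<\delta n$, then for every $A'\subseteq A$ with $|A'|>s/10$, at most $|A\setminus A'|$ parties in $H_0$ have no failed check on $A'$.
\end{enumerate}
\end{lemma}

The three lemmas below are deterministic consequences of (T1)--(T5). They hold whatever the parties outside $H$ send in the second round.

\subsection{Large slack: authenticating the list}

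\begin{lemma}\label{lem:large}
Assume (T1) and (T2). No $g\in\mc{L}$ other than $f$ is endorsed by $t+1$ parties. If $s\ge\delta n$, then $f\in\mc{L}$ and $f$ is endorsed by $t+1$ parties.
\end{lemma}

\begin{IEEEproof}
Let $g\in\mc{L}$ with $g\ne f$. On $G$ the delivered blocks are those of $f$, so $|\Agr(g)\cap G|\le t$. A party in $H$ has fewer than $(t/n+\delta/4)d$ checks on $\Agr(g)\cap G$ and fewer than $\delta d/4$ passing checks on $A$. It therefore does not endorse $g$, and only $t$ other parties remain.

If $s\ge\delta n$, then $\Agr(f)\supseteq G$ and $|G|\ge t+1+\delta n$, so $f\in\mc{L}$. By (T2), each party in $H$ has more than $(t/n+3\delta/4)d$ checks on $G$. All of these pass, so the party endorses $f$.
\end{IEEEproof}

\subsection{Small slack: locating the altered records}

When $s=0$ every unaltered block is needed, and the decoder must find $A$ exactly. In general it can afford to misclassify $s$ parties. The matching step comes within a constant factor of this allowance.

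\begin{lemma}[The suspects]\label{lem:match}
Assume (T5) and $s<\delta n$. Then
\begin{align*}
|A\setminus X|\le s/10,\qquad|X\cap G|\le11s/10.
\end{align*}
\end{lemma}

\begin{IEEEproof}
A check of a party in $H$ on a party in $H$ always passes. Hence $N(H)$ is disjoint from $H$, and $\sur(H)\ge(t+1)-t=1$.

No vertex of $I$ has a neighbor in $U$, so $N(I)\subseteq N(U)\setminus U$. Therefore
\begin{align*}
\sur(I)\ge|U\setminus N(U)|-|N(U)\setminus U|=\sur(U),
\end{align*}
and $I$ also has maximum surplus. The sets $I$ and $X=N(I)$ are disjoint and $|I|>|X|$. It follows that $|X|\le t$.

Let $B=I\cap H$. We have $N(I\cup H)=N(I)\cup N(H)$ and $N(B)\subseteq N(I)\cap N(H)$. Together with the maximality of $\sur(I)$, this gives
\begin{align*}
\sur(B)&\ge\sur(I)+\sur(H)-\sur(I\cup H)\\
&\ge\sur(H)\ge1.
\end{align*}
Put $A'=A\setminus N(B)$. No party in $B$ has a failed check on $A'$, and
\begin{align*}
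|B|>|N(B)|\ge|A\setminus A'|.
\end{align*}
By (T5) this forces $|A'|\le s/10$. Since $N(B)\subseteq X$, we obtain $|A\setminus X|\le s/10$. Finally,
\begin{align*}
|X\cap G|=|X|-|A|+|A\setminus X|\le s+s/10.
\end{align*}
\end{IEEEproof}

The correction step relies on passing checks. The adversary cannot take these away from a party without corrupting the parties that make them. It can add passing checks, but the definition of $T$ limits how many of those are counted.

\begin{lemma}[The correction step]\label{lem:rescue}
Assume (T1), (T3), (T4), (T5) and $s<\delta n$. Then
\begin{align*}
|S|\ge t+1+2|S\cap A|.
\end{align*}
\end{lemma}

\begin{IEEEproof}
We first bound the number of altered records in $S$. The set $T\setminus H$ lies in $(G\setminus H)\cup(A\setminus X)$, so it has at most $11s/10$ members. Each of them has at most $d/100$ passing checks on $X$. By (T1), every party in $Y\cap A$ receives at least $d/8-d/16=d/16$ passing checks from $T\setminus H$. Hence
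\begin{align*}
|Y\cap A|\le16\cdot\frac{11s}{10}\cdot\frac1{100}\le\frac s5.
\end{align*}
With Lemma \ref{lem:match} this gives
\begin{align}
|S\cap A|\le3s/10.\label{eq:SA}
\end{align}

We next bound the number of unaltered records outside $S$. Let $F=X\cap G$ and $J=G\setminus S=F\setminus Y$. We claim that
\begin{align}
|J|\le s/5.\label{eq:GS}
\end{align}
If $s=0$, then $F$ is empty and there is nothing to prove. Suppose that $s\ge1$, and recall that $|F|\le11s/10$.

Let $Z_1=H\setminus(X\cup T)$. A party in $Z_1$ has more than $d/100$ passing checks on $X$. Fewer than $\delta d/4\le d/200$ of these are on $A$, so the party has more than $d/200$ checks on $F$. If $Z_1$ had $2s$ members, they and $F$ would violate (T4) with $h=2s$. Thus $|Z_1|<2s$.

Now let $Z=H_0\setminus(H\cap T)$. Then $Z\subseteq(H_0\setminus H)\cup F\cup Z_1$, so $|Z|\le5s$ by (\ref{eq:sets}). Take any $j\in J$. By (T3) it receives at least $d/4$ checks from $H_0$. Those from $H\cap T$ are seen by the decoder and pass. Since $j\notin Y$, there are fewer than $d/8$ of them. So $j$ receives at least $d/8$ checks from $Z$. Applying (T4) with $h=5s$ gives
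\begin{align*}
|J|\,d/8\le e(Z,J)<5sd/200,
\end{align*}
which proves (\ref{eq:GS}).

Combining (\ref{eq:SA}) and (\ref{eq:GS}),
\begin{align*}
|S|-2|S\cap A|&=|G|-|J|-|S\cap A|\\
&\ge t+1+s-s/2\ge t+1.
\end{align*}
\end{IEEEproof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{IEEEproof}
The share size was computed after Algorithm I, and privacy is Lemma \ref{lem:priv}. Apart from Lemma \ref{lem:list}, the algorithms use only field arithmetic, linear algebra, counting, bipartite matching and Reed--Solomon unique decoding. They therefore run in polynomial time.

Consider the modified dealer, and suppose that (T1)--(T5) hold. By Lemma \ref{lem:large}, any output in step \ref{step:list} is correct, and such an output is produced whenever $s\ge\delta n$. So if the decoder continues, then $s<\delta n$ and Lemma \ref{lem:rescue} applies. Each polynomial has degree less than $k(t+1)$ and is given at $k|S|$ points, of which at most $k|S\cap A|$ are wrong. Since $k|S|\ge k(t+1)+2k|S\cap A|$, unique decoding returns $f$.

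The actual dealer agrees with the modified dealer whenever the keys are masking. By Lemmas \ref{lem:tags} and \ref{lem:typical}, the error is at most
\begin{align*}
2^{-\kappa-1}+2n\theta+ne^{-2d}.
\end{align*}
The second term is at most $2^{-\kappa-2}$ by (\ref{eq:theta}). So is the third, because $d\ge\kappa+\log n$ and $n\ge3$. The total is at most $2^{-\kappa}$.
\end{IEEEproof}

\subsection{An application to message transmission}

Suppose that a sender and a receiver share no key and are joined by $n=2t+1$ wires, of which an adversary reads and controls $t$ \cite{DolevDWY}. Sending $\sigma_j$ on wire $j$ delivers an $m$-bit message in a single transmission, with perfect privacy and error $2^{-\kappa}$. Each wire carries $m+O(\kappa+\log(nm))$ bits. By Theorem \ref{thm:conv}, every such one-way protocol has a wire that carries at least $m+\kappa-7$ bits.

\section{Discussion}

We have shown that robust secret sharing with the largest possible number of corruptions needs $\Theta(\kappa)$ extra bits per share once $\kappa\ge\log(nm)$. When the corrupted parties leave many records unaltered, the problem resembles the channel with nosy noise, and a list decoder followed by short authentication keys solves it. When they alter almost all of their records, the same keys locate the alterations. Two rounds are necessary against a rushing adversary, as we note after the proof of Theorem \ref{thm:conv}.

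Several questions remain. Our constants are very large, including the exponent in the running time of the list decoder, and the scheme is not practical as it stands. The best coefficient of $\kappa$ in the overhead is unknown. It is also open whether the terms $\log n$ and $\log m$ are needed when $\kappa$ is smaller than they are, for example when the error is a small constant.

\appendix

\subsection{Proof of Lemma \ref{lem:walk}}

\begin{IEEEproof}
Inequality (\ref{eq:chern}) is the expander Chernoff bound \cite[Theorem 1]{Healy}. For a graph whose nontrivial eigenvalues have modulus at most $\rho$, that bound is $2\exp(-\epsilon^2(1-\rho)d/4)$.

For the other two inequalities we use a comparison as in \cite{LeonP}. Let $W$ be the transition matrix and let $\Pi$ be the matrix with all entries $1/n$. Put $W'=\frac34\Pi+\frac14\mathrm{Id}$, so that $W\preceq W'$. For $z>0$, let $\phi$ equal $z$ on $U$ and $1$ elsewhere, and let $Q=\mathrm{diag}(\sqrt\phi)$. Write $\bar\phi$ for the mean of $\phi$. In the inner product of the uniform distribution,
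\begin{align*}
\expe[z^R]=\left\langle\sqrt\phi,(QWQ)^{d-1}\sqrt\phi\right\rangle.
\end{align*}
The matrix $QWQ$ is symmetric with nonnegative entries, so its norm is its largest eigenvalue. This is at most the largest eigenvalue $\xi$ of $QW'Q$. The Rayleigh quotient of $QW'Q$ at $\sqrt\phi$ is at least $\bar\phi=\|\sqrt\phi\|^2$. Hence $\bar\phi\le\xi$ and $\expe[z^R]\le\xi^d$.

If $z\le1$, then $\xi\le\frac34\bar\phi+\frac14=1-\frac34(1-z)\mu$, which gives (\ref{eq:low}).

If $z=2$, consider the nonnegative matrix $W'Q^2$, which is similar to $QW'Q$. It maps the positive vector $\phi$ to $\frac34(1+3\mu)+\frac14\phi^2$. This is entrywise at most $(1+\frac94\mu)\phi$. Therefore $\xi\le1+\frac94\mu\le e^{3\mu}$, which gives (\ref{eq:up}).
\end{IEEEproof}

\subsection{Proof of Lemma \ref{lem:tags}}

\begin{IEEEproof}
We use the following consequence of the nondegeneracy of the trace form. If $c_1,\dots,c_h\in\F$ are linearly independent over $\mathrm{GF}(2)$ and $\beta$ is uniform, then the bits $\Tr(\beta c_1),\dots,\Tr(\beta c_h)$ are uniform and independent.

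(a) The first assertion is immediate. Let $E$ be the set of indices $e$ whose target $j$ has $x_j'\ne x_j$. For $e\in E$, let $\Delta_e=x_j'-x_j$, a nonzero polynomial of degree at most $L$. The recomputed bit differs from $\tau_{ie}$ by $\Tr(\beta_ic_e)$, where $c_e=\alpha_i^{e(L+1)}\Delta_e(\alpha_i)$.

For nonempty $E'\subseteq E$, the summands of $\sum_{e\in E'}z^{e(L+1)}\Delta_e(z)$ occupy disjoint ranges of degrees. The sum is therefore a nonzero polynomial, of degree less than $(bd+1)(L+1)$. There are fewer than $2^{bd}$ such sets $E'$. Except with probability at most $\theta$, the element $\alpha_i$ is a root of none of these polynomials. In that case the $c_e$ are linearly independent, and the differences are uniform and independent bits. A check passes exactly when its $b$ differences vanish.

(b) Fix $j$. By (\ref{eq:up}) with $\mu=1/n$, applied to $n$ independent walks, party $j$ receives more than $8d$ checks with probability at most $e^{3d}2^{-8d}\le e^{-2d}$. Condition on walks for which it receives at most $8d$.

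There are then at most $8bd$ relevant pairs $(i,e)$. The sum over a nonempty subset of them has the form $\sum_i\beta_ip_i(\alpha_i)$, where the $p_i$ are polynomials of degree at most $bd(L+1)$ and some $p_i$ is nonzero. If $p_i(\alpha_i)\ne0$ for this $i$, the sum is uniform in $\F$. So it vanishes with probability at most $(bd(L+1)+1)2^{-w}$. A union bound over the subsets gives at most $\theta$, and a union bound over $j$ completes the proof.
\end{IEEEproof}

\subsection{Proof of Lemma \ref{lem:list}}

\begin{IEEEproof}
We use the decoder of Guruswami and Wang \cite{GuruswamiW}. Consider a $k$-folded Reed--Solomon code of rate $r$, and let $1\le\nu\le k$. In polynomial time their algorithm finds an affine space of dimension at most $\nu-1$ that contains every polynomial whose encoding differs from the received word in at most a fraction
\begin{align*}
\frac{\nu}{\nu+1}\left(1-\frac{kr}{k-\nu+1}\right)
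\end{align*}
of the blocks. Here $r=(t+1)/n\le2/3$ and $k-\nu+1=\nu^2+1$. The fraction is therefore at least $1-r-2/\nu=1-r-\delta/2$. So for each of the $\lambda$ components we can list all polynomials that agree in at least $t+1+\delta n$ blocks. There are at most $q^{\nu-1}=n^{O(1)}$ of them.

We combine the components by a tree argument, as in \cite{GopalanGR}. The nodes at depth $p$ are the tuples $(g_1,\dots,g_p)$ whose common agreement set has at least $t+1+\delta n$ elements. A node has at most $q^{\nu-1}$ children, and the nodes at depth $\lambda$ form $\mc{L}$.

The agreement sets of two siblings lie in that of their parent and share at most $t$ elements. So whenever a node has two or more children, the agreement set of each child is smaller than that of the parent by more than $\delta n$. A path from the root thus meets at most $1/\delta$ such nodes. Every level has at most $q^{(\nu-1)/\delta}=n^{O(1)}$ nodes, and the tree can be built level by level.
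\end{IEEEproof}

\subsection{Proof of Lemma \ref{lem:typical}}

\begin{IEEEproof}
Fix the secret, the records and the adversary's coins. With the modified dealer, the second part of share $i$ is now a function of key $i$ alone. Up to the delivery of the first round, the adversary is a decision tree that queries the keys of the parties it corrupts. Condition on its view at that time. This fixes $H_0$, the delivered records, $A$, $G$, $s$ and $\mc{L}$. The keys of the parties in $H_0$ remain uniform and independent.

By Lemma \ref{lem:tags}(a), at a cost of $n\theta$ in probability we may assume that, given the walks, the checks of $H_0$ on $A$ pass independently with probability $\eta=2^{-18}$. We show that each property then fails with probability at most $n^{O(1)}e^{-\Omega(d)}$, once $C$ is large enough for the geometric series below to converge. Increasing $C$ further makes the total at most $2^{-\kappa-1}$.

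\textbf{Property (T1).} A binomial variable reaches a value $y$ that is at least six times its mean with probability at most $2^{-y}$ \cite[Theorem 4.4]{MitzenmacherU}. Since $6\eta<\delta/4$, a given $i$ violates the first assertion with probability at most $2^{-\delta d/4}$. As in the proof of Lemma \ref{lem:tags}(b), a given $j$ receives at most $8d$ checks from $H_0$ except with probability $e^{-2d}$. In that case it violates the second assertion with probability at most $2^{-d/16}$, because $48\eta<1/16$. Take a union bound over $i$ and $j$.

\textbf{Property (T2).} The sets $\Agr(g)\cap G$ are fixed, and by Lemma \ref{lem:list} there are $n^{O(1)}$ of them. Apply (\ref{eq:chern}) with $\epsilon=\delta/4$ to each such set and each $i\in H_0$.

\textbf{Property (T3).} Apply (\ref{eq:low}) with $z=2/3$ and $\mu=1/n$ to the $|H_0|\ge n/2$ independent walks. A given party receives fewer than $d/4$ checks with probability at most $(3/2)^{d/4}e^{-d/8}\le e^{-d/50}$.

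\textbf{Property (T4).} Fix $h$, $Z$ and $J$. By (\ref{eq:up}),
\begin{align*}
\expe\big[2^{e(Z,J)}\big]\le e^{3dh^2/n}\le e^{15\delta dh}.
\end{align*}
Hence $e(Z,J)\ge dh/200$ has probability at most $e^{15\delta dh}2^{-dh/200}\le e^{-dh/1000}$. There are at most $(n+1)^{2h}$ pairs $(Z,J)$. The failure probability is therefore at most $\sum_{h\ge1}\big((n+1)^2e^{-d/1000}\big)^h$.

\textbf{Property (T5).} Let $s<\delta n$. A violation yields sets $A'\subseteq A$ and $B\subseteq H_0$ such that no party in $B$ has a failed check on $A'$, with sizes
\begin{align*}
a=|A'|>s/10,\qquad c=|B|=|A|-a+1.
\end{align*}
Both sizes are at least $1$. Also $a+c=t+1-s>(1/2-\delta)n$, so $\max\{a,c\}\ge n/5$. Put $h=\min\{a,c\}$.

By (\ref{eq:low}) with $z=\eta$, one party has no failed check on $A'$ with probability at most $e^{-ad/(2n)}$. A given pair $(A',B)$ is therefore a violation with probability at most
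\begin{align*}
e^{-acd/(2n)}\le e^{-hd/10}.
\end{align*}

We now count the pairs with given sizes. If $h=c$, specify $B$ and $A\setminus A'$, which have $c$ and $c-1$ elements. This gives at most $n^{2h}$ pairs. If $h=a$, specify $A'$ and $H_0\setminus B$. The latter set has a fixed size, which is at most
\begin{align*}
(t+1+s)-c=2s+a\le21a.
\end{align*}
This gives at most $n^{22h}$ pairs. Each $h$ arises from at most two choices of $(a,c)$, so the failure probability is at most $2\sum_{h\ge1}\big(n^{22}e^{-d/10}\big)^h$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{thm:conv}}

\begin{IEEEproof}
Let $\omega$ be the overhead and $\psi$ the decoder, and let the secret $M$ be uniform. Write $V$ for the first $t$ shares, $O$ for the middle share and $V'$ for the last $t$ shares. By privacy, each of $V$, $O$ and $V'$ is independent of $M$.

Fix a value $v_0'$ of the last $t$ shares, and define
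\begin{align*}
\mc{Z}(v,M)=\{o:\psi(v,o,v_0')=M\}.
\end{align*}
An adversary could submit $v_0'$, so $\prob(O\notin\mc{Z}(V,M))\le2^{-\kappa}\le1/16$. For fixed $v$ these sets are disjoint as $M$ varies, so $\expe|\mc{Z}(V,M)|\le2^\omega$. By Markov's inequality, the event
\begin{align*}
\mc{E}=\{O\in\mc{Z}(V,M),\ |\mc{Z}(V,M)|\le2^{\omega+4}\}
\end{align*}
has probability at least $7/8$. Let $p(o,v',M)$ be the conditional probability of $\mc{E}$ given $O=o$, $V'=v'$ and $M$. Then $p\ge1/2$ with probability at least $3/4$. Define $p'(o,v,M)$ in the same way, with the two groups of $t$ parties exchanged.

Let $(M,M')$ be a uniform pair of distinct secrets. In the first attack the secret is $M$, and the adversary corrupts the first $t$ parties. It guesses $O$ uniformly from $\mc{Z}(V,M)$. It then submits a sample from the law of $V$ given the guessed value and the secret $M'$. If either step is undefined, it acts arbitrarily. The second attack is symmetric: the secret is $M'$, and the last $t$ parties are corrupted and imitate the secret $M$. Define the distribution
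\begin{align*}
\pi=P(M,M')\,P(o)\,P(v\mid o,M')\,P(v'\mid o,M).
\end{align*}

Consider the event that the pair is $(M,M')$, the guess is correct, and the decoder receives $(v,o,v')$. Its probability is at least $2^{-\omega-4}p(o,v',M)\,\pi$ in the first attack, and at least $2^{-\omega-4}p'(o,v,M')\,\pi$ in the second. On a set of $\pi$-measure at least $1/2$, both $p$ and $p'$ are at least $1/2$. At every point, $\psi(v,o,v')$ is wrong for at least one of the two attacks. The two error probabilities thus sum to at least $2^{-\omega-6}$. Hence $2^{1-\kappa}\ge2^{-\omega-6}$, that is, $\omega\ge\kappa-7$.
\end{IEEEproof}

If reconstruction has only one round, a rushing adversary sees $O$ and need not guess it. The two error probabilities then sum to at least $1$, whatever the overhead.

\end{document}
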